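\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\def\C{\mathbf C}\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\P{\mathbf P}
\def\Gm{\mathbf G_{\mathrm m}}
\def\an{{\mathrm{an}}}
\def\PGL{\operatorname{PGL}}\def\GL{\operatorname{GL}}
\def\abs#1{\lvert#1\rvert}
\let\bar\overline \let\tilde\widetilde \let\phi\varphi

\title{The Ax-Lindemann theorem for general non-archimedean uniformizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

\subsection{}
Schanuel's conjecture has a functional counterpart, which is a theorem of Ax~\cite{ax71}. It has the following geometric consequence. If $V$ is an algebraic subvariety of $(\C^\times)^n$, then every irreducible algebraic subvariety of~$\C^n$ which is maximal in $\exp^{-1}(V)$ is \emph{bi-algebraic}: its image under~$\exp$ is again algebraic. Results of this shape are known as Ax-Lindemann theorems. Pila~\cite{pila} obtained one for products of modular curves, and Klingler, Ullmo and Yafaev~\cite{kuy} for all Shimura varieties. The stronger Ax-Schanuel inequality for Shimura varieties is due to Mok, Pila and Tsimerman~\cite{mpt}.

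Chambert-Loir and Loeser carried Pila's counting method over to $p$-adic uniformization. Call a subvariety \emph{flat} if it is defined by equations $z_i=c$ and $z_j=g\cdot z_i$, with $g$ a homography.

\begin{theo}[Chambert-Loir--Loeser~\cite{cll}]\label{theo.cll}
Let $F$ be a finite extension of~$\Q_p$. Let $\Gamma_1,\dots,\Gamma_n$ be Schottky subgroups of $\PGL(2,F)$ of ranks~$\geq2$, defined over a number field, and let $p\colon\Omega\to X^\an$ be the uniformization of the product of the corresponding Mumford curves. Let $V$ be an irreducible subvariety of~$X$ and let $W$ be a maximal irreducible algebraic subvariety of $p^{-1}(V^\an)$. Then the irreducible components of~$W_{\C_p}$ are flat.
\end{theo}

\subsection{}
A method which uses no counting has since been found by Bl\'azquez-Sanz, Casale, Freitag and Nagloo~\cite{bcfn}. They prove an Ax-Schanuel theorem for flat principal bundles in characteristic zero, assuming that the Galois group is \emph{sparse}, which means roughly that no proper analytic subgroup is Zariski dense. Semisimple groups are sparse, so that their method can dispense with the number field in theorem~\ref{theo.cll}; tori of dimension~$\geq2$ are not. Binyamini, Novikov and Saettone~\cite{bns} adapted the method to odd characteristic for the groups $\PGL(2)^n$, and obtained an Ax-Schanuel theorem for the Drinfeld $j$-function. On the commutative side, Huynh, Sun and Xie~\cite{hsx} proved a non-archimedean Ax-Lindemann theorem for totally degenerate abelian varieties, and Kowalski~\cite{kowalski} gave versions of Ax's results~\cite{ax72} in positive characteristic.

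\subsection{}
We show here that the Ax-Lindemann theorem is a general property of non-archimedean uniformization. The ground field may have any characteristic, $\Omega$ may be any open subset of a smooth variety acted on by a connected algebraic group~$G$, and $\Gamma$ any subgroup of~$G$ acting freely, properly discontinuously and cocompactly on~$\Omega$. We prove three results.

First, the Ax-Lindemann theorem holds whenever $G$ is linear, even if $\Gamma\backslash\Omega$ is not algebraic. When $\Gamma\backslash\Omega$ is projective, it suffices that the abelian part of~$G$ have good reduction (theorem~\ref{mt}). The latter condition is the exact one: every abelian variety with bad reduction is the abelian part of a counterexample (proposition~\ref{prop.bad}).

Second, this is a consequence of an Ax-Schanuel inequality for the flat bundle attached to any topological Galois covering of a proper space and any linear representation of its group (theorem~\ref{theo.bundle}). No sparsity is assumed. The same statement over~$\C$ is false (\S\ref{ss.complex}).

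Third, for products of Mumford curves, the algebraicity of~$W$ is not needed. It is enough that $W$ extend analytically across a point of the product of the limit sets (theorem~\ref{theo.analytic}). This is a local and non-archimedean counterpart of the hyperbolic Bloch-Ochiai theorem of Ullmo and Yafaev~\cite{uy}.

We do not treat the case where $G$ is not linear and $\Gamma\backslash\Omega$ is not projective, and we classify the bi-algebraic subvarieties only for products of Mumford curves.

\subsection{}
The proof has two halves. The first one attaches a germ of analytic subgroup of~$G$ to an intersection with a leaf. This idea belongs to~\cite{bcfn}. Working with the germ itself rather than with its Lie algebra, as one must in positive characteristic, is the approach of~\cite{bns}, and section~\ref{sec.leaf} is a version of that argument for analytic spaces.

The second half replaces sparsity. A commutator argument, modelled on a classical one of Chevalley for Lie algebras, reduces it to commutative groups. There we use facts with no complex analogue, notably that analytic homomorphisms from a torus to a linear group are algebraic. In the projective case they are brought into play by the Raynaud uniformization of Jacobians, and in the general case by averaging over roots of unity on an annulus.

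\section{Statement of the theorems}

\subsection{Analytic spaces}
Let $K$ be an algebraically closed field, of any characteristic, complete for a nontrivial non-archimedean absolute value. We use strictly $K$-analytic spaces in the sense of Berkovich~\cite{ber90,ber93}. They are good, separated and reduced; unless they are called affinoid, they have no boundary, so that they are proper when they are compact. Their $K$-points are dense, and a smooth $K$-point has a basis of neighborhoods which are open polydiscs. We often write~$Y$ for the analytification of a variety~$Y$.

An \emph{analytic subset} is always closed. We use freely the theory of irreducible components and of normalization~\cite{conrad,ducros}, the proper mapping theorem~\cite{kiehl} and \textsc{gaga}. We also use the identity principle: an analytic subset of an irreducible space which has an interior point is the whole space.

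A \emph{$\Gamma$-covering} is a topological covering, not necessarily connected, on whose fibers the group~$\Gamma$ acts simply transitively. If the base is irreducible, then $\Gamma$ permutes transitively the irreducible components of the covering, as one sees by normalizing.

\subsection{Algebraic groups}\label{ss.groups}
Algebraic groups and their subgroups are taken smooth. Let $G$ be a connected algebraic group over~$K$, with neutral element~$e$. It is an extension of an abelian variety~$B$, its \emph{abelian part}, by a connected linear group~$L$. Embed $L$ in $\GL(r)$, let $\bar L$ be its closure in $\P(\mathrm M_r\oplus K)$, and set $\bar G=G\times^L\bar L$. This is a projective completion of~$G$ to which left translations extend. It is closed in the projectivization of a $G$-equivariant vector bundle on~$B$.

\subsection{Uniformizations}
Let $G$ act faithfully on a smooth irreducible variety~$P$. Let $\Omega$ be a non-empty open subset of~$P^\an$, stable under a subgroup~$\Gamma$ of~$G(K)$. A \emph{uniformization} is a morphism $p\colon\Omega\to X$ onto a proper analytic space which is a $\Gamma$-covering. We consider the following two conditions:
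\begin{itemize}
\item[(a)] the group $G$ is linear;
\item[(b)] the space $X$ is projective and $B$ has good reduction.
\end{itemize}

Following~\cite{cll}, an irreducible analytic subset~$W$ of~$\Omega$ is said to be \emph{algebraic} if it is an irreducible component of $Y\cap\Omega$ for some closed subvariety~$Y$ of~$P$. Equivalently, its Zariski closure in~$P$ has dimension $\dim W$. It is \emph{bi-algebraic} if it is also an irreducible component of $p^{-1}(V)$ for some irreducible analytic subset~$V$ of~$X$; then $p(W)=V$. When $X$ is projective, such a~$V$ is an algebraic variety.

\begin{theo}[Ax-Lindemann]\label{mt}
Let $p\colon\Omega\to X$ be a uniformization satisfying {\upshape(a)} or {\upshape(b)}. Let $V$ be an analytic subset of~$X$. Then every irreducible algebraic subset of~$\Omega$ which is maximal among those contained in $p^{-1}(V)$ is bi-algebraic.
\end{theo}

\subsection{Monodromy}\label{ss.monodromy}
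More generally, let $p\colon\tilde X\to X$ be a $\Gamma$-covering and let $\rho\colon\Gamma\to G(K)$ be a homomorphism; for a uniformization, $\tilde X=\Omega$ and $\rho$ is the inclusion. Let $A$ be an irreducible analytic subset of an open subset of~$\tilde X$, and let $V$ be the Zariski closure of $p(A)$ in~$X$. Since $p(A)$ meets the smooth locus of~$V$, exactly one irreducible component~$\tilde V$ of $p^{-1}(V)$ contains~$A$. We write $\Gamma_V$ for the stabilizer of~$\tilde V$ in~$\Gamma$, and $H_V$ for the neutral component of the Zariski closure of $\rho(\Gamma_V)$ in~$G$.

\begin{theo}[Ax-Schanuel]\label{theo.as}
Let $p\colon\Omega\to X$ be a uniformization satisfying {\upshape(a)} or {\upshape(b)}, and let $A$, $V$, $\tilde V$ be as in \S\ref{ss.monodromy}.
\begin{enumerate}
\item Let $Y$ and $Q$ be the Zariski closures of $A$ and of~$\tilde V$ in the variety~$P$. Then
\[ \dim Y+\dim V\geq\dim A+\dim Q. \]
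\item Let $\bar P$ be a completion of~$P$ and let $\mathscr G$ be the Zariski closure of the graph of~$p|_A$ in $\bar P\times X$. Then, for every $a\in A(K)$,
\[ \dim\mathscr G\geq\dim A+\dim(H_V\cdot a). \]
\end{enumerate}
\end{theo}

\subsection{Flat bundles}\label{ss.bundles}
In the situation of \S\ref{ss.monodromy}, let $\Gamma$ act on $\tilde X\times\bar G$ by $\gamma(z,g)=(\gamma z,\rho(\gamma)g)$, and set
\[ E=\Gamma\backslash(\tilde X\times G),\qquad \bar E=\Gamma\backslash(\tilde X\times\bar G),\qquad E_B=\Gamma\backslash(\tilde X\times B). \]
Thus $E$ is a flat principal bundle over~$X$, of which the image of $\tilde X\times\{e\}$ is a leaf, and $\bar E$ is proper over~$X$. If $E_B$ is projective, then so is~$\bar E$, by \S\ref{ss.groups} and \textsc{gaga}. Throughout the paper, $\phi\colon\tilde X\times\bar G\to\bar G$ denotes the second projection.

\begin{theo}\label{theo.bundle}
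Let $X$ be any proper analytic space, and let $\tilde X$, $\rho$, $A$, $V$ be as in \S\ref{ss.monodromy}. Assume either that $G$ is linear, or that $E_B$ is projective and $B$ has good reduction. Let $Z$ be the Zariski closure in~$\bar E$ of the image of $A\times\{e\}$. Then
\[ \dim Z\geq\dim A+\dim H_V. \]
\end{theo}

\subsection{Mumford curves}\label{ss.mumford}
Let $\Gamma_1,\dots,\Gamma_n$ be arbitrary Schottky subgroups of $\PGL(2,K)$ of ranks~$\geq2$; see~\cite{gvdp}. The limit set~$\mathscr L_i$ of~$\Gamma_i$ is an infinite compact subset of $\P_1(K)$. It is the closure of the set of fixed points of the nontrivial elements of any subgroup of finite index. Its complement~$\Omega_i$ in~$\P_1^\an$ is connected, and $X_i=\Gamma_i\backslash\Omega_i$ is a projective curve. Taking products gives a uniformization $p\colon\Omega\to X$, with $P=\P_1^n$ and $G=\PGL(2)^n$.

The bijective morphisms $\tau\colon\P_1\to\P_1$ are the maps $z\mapsto g\cdot z^q$, where $g$ is a homography and $q$ is a power of the characteristic exponent of~$K$. An irreducible analytic subset of~$\Omega$ is \emph{geodesic} if it is defined by equations $z_i=c$ and $z_j=\tau(z_i)$, where $\tau$ is such a map and the groups $\tau\Gamma_i\tau^{-1}$ and~$\Gamma_j$ are commensurable. We shall see that bi-algebraic subsets are geodesic, so that theorem~\ref{mt} contains theorem~\ref{theo.cll} (\S\ref{ss.recover}).

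\begin{theo}\label{theo.analytic}
In the situation of \S\ref{ss.mumford}, let $R$ be a smooth connected analytic space and let $f=(f_1,\dots,f_n)\colon R\to\P_1^n$ be an analytic map. Assume that each~$f_i$ either is constant with value in~$\Omega_i$, or is nonconstant and takes some value in~$\mathscr L_i$. Let $W$ be a non-empty open subset of $f^{-1}(\Omega)$. Then the Zariski closure of $p(f(W))$ is the image under~$p$ of a geodesic subset containing $f(W)$.
\end{theo}

For instance, the~$f_i$ may be any nonconstant convergent power series with $f_i(0)\in\mathscr L_i$, on an arbitrarily small polydisc. Some condition at the boundary is necessary, since $f$ could otherwise parameterize a small piece of $p^{-1}(V)$ for an arbitrary~$V$.

\section{Examples and counterexamples}

\subsection{}
Besides Mumford curves, theorems~\ref{mt} and~\ref{theo.as} apply to the quotients of Drinfeld's symmetric space of dimension~$d$ over a local field~$F$ by the torsion-free cocompact lattices of $\PGL(d+1,F)$; see~\cite{mustafin}. They apply to the Raynaud uniformization of every abelian variety, for which $P=\Omega=G$ is an extension of an abelian variety with good reduction by a torus~\cite{bl}. They also apply to all products of these examples. Condition~(a) covers non-algebraic quotients as well, such as Hopf manifolds and arbitrary tori $\Gm^d/\Lambda$.

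For the next two paragraphs, we fix a simple abelian surface $A_0=\Gm^2/\Lambda$. One gets such a surface from a symmetric period matrix $(q_{ij})$ with $(-\log\abs{q_{ij}})$ positive definite and $q_{11},q_{12},q_{22}$ multiplicatively independent. Each factor of~$\Gm^2$ has Zariski dense image in~$A_0$.

\begin{prop}\label{prop.bad}
Let $B$ be an abelian variety which does not have good reduction. There is a uniformization with $G=\Gm^2\times B$ and $X$ projective for which the conclusion of theorem~\ref{mt} fails.
\end{prop}
\begin{proof}
The Raynaud uniformization of~$B$ provides a nontrivial analytic homomorphism $j\colon\Gm\to B$. Take $P=\Omega=G$, $X=A_0\times B$ and
\[ p(t,b)=(t\bmod\Lambda,\ b-j(t_1)),\qquad\Gamma=\ker(p). \]
The inverse image of $V=A_0\times\{0\}$ is the irreducible surface $b=j(t_1)$. It is not algebraic, because algebraic maps from~$\Gm$ to~$B$ are constant. The algebraic curve~$W$ given by $t_1=1$, $b=0$ is therefore maximal in $p^{-1}(V)$. Its image is Zariski dense in the surface~$V$, so $W$ is not bi-algebraic.
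\end{proof}

\subsection{}
One might hope to replace~$Q$, in theorem~\ref{theo.as}, by a bi-algebraic subset containing~$A$. This is possible for products of Mumford curves, but not in general, even if (a) and (b) both hold.

Indeed, let $u$ be a nonconstant invertible theta function on~$\Omega_1$, so that $u(\gamma z)=c(\gamma)u(z)$ for a character~$c$ of~$\Gamma_1$ \cite[chapter~II]{gvdp}. Let $\Omega=\Omega_1\times\Gm^2$, let $\Gamma\subset\PGL(2)\times\Gm^2$ consist of the elements $(\gamma,(c(\gamma),1)\lambda)$ with $\gamma\in\Gamma_1$, $\lambda\in\Lambda$, and set
\[ p(z,t)=\big(z\bmod\Gamma_1,\ (t_1/u(z),t_2)\bmod\Lambda\big)\in X_1\times A_0. \]
Take $V=X_1\times\{0\}$ and $A=\tilde V=\{(z,u(z),1)\}$. The commutator subgroup of~$\Gamma_1$ is Zariski dense in $\PGL(2)$ and fixes~$u$, whence $Y=Q=\P_1\times\Gm\times\{1\}$. The image of $Q\cap\Omega$ is Zariski dense, so $\Omega$ is the only bi-algebraic subset containing~$A$. But $\dim Y+\dim V=3$, whereas $\dim A+\dim\Omega=4$.

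\subsection{}\label{ss.complex}
Theorem~\ref{theo.bundle} fails over~$\C$. Let $X=\C^2/\Lambda$ be a simple abelian surface, let $G=\Gm^2$, and let $\rho$ be the restriction to~$\Lambda$ of $\sigma(z)=(\exp(z_1),\exp(\sqrt2\,z_1))$. Its image is Zariski dense. Let $A$ be the line $z_1=0$. Then $V=X$, and $Z$ is the section of~$E$ defined by~$\sigma$. Thus $\dim Z=2$ and $\dim A+\dim H_V=3$.

\section{Topological coverings of proper spaces}

\begin{lemm}\label{lemm.index}
Let $M\to M'$ be a surjective morphism of irreducible proper spaces. Consider a $\Gamma$-covering of~$M'$ and an irreducible component~$\tilde M$ of its pull-back to~$M$. The image~$\tilde M'$ of~$\tilde M$ is an irreducible component of the given covering, and the stabilizer of~$\tilde M$ has finite index in that of~$\tilde M'$.
\end{lemm}
\begin{proof}
The morphism between the two coverings is proper and surjective. The images of the components $\gamma\tilde M$ thus form a locally finite cover by irreducible analytic subsets. As they are translates of one another, they are the irreducible components. If $\gamma$ stabilizes~$\tilde M'$, then $\gamma\tilde M$ meets the fiber over a given point of~$\tilde M'$. This fiber is compact, and so meets only finitely many components.
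\end{proof}

The next lemma is well known for the spaces~$\Omega_i$.

\begin{lemm}\label{lemm.liouville}
Let $\tilde M$ be a connected topological covering of a proper space~$M$. Every bounded analytic function on~$\tilde M$ is constant.
\end{lemm}
\begin{proof}
Each point of~$M$ has affinoid neighborhoods $O$ and~$O'$ such that $O$ is connected and contained in the interior of~$O'$, and the covering is trivial over~$O'$. Fix $x\in O(K)$. By \cite[6.4.3]{bgr}, there is a surjection from a Tate algebra $K\langle t_1,\dots,t_r\rangle$ to $\mathscr O(O')$ whose residue norm is the supremum norm; we may assume that $t_i(x)=0$. Since $M$ has no boundary, at each point of~$O$ one has $\abs{t_i-c}<1$ for some $c\in K$ \cite[\S2.5]{ber90}. As $O$ is connected and compact, there is $\theta<1$ such that $\abs{t_i}\leq\theta$ on~$O$ for all~$i$. Hence
\[ \sup_O\abs{v-v(x)}\leq\theta\sup_{O'}\abs{v-v(x)}\qquad(v\in\mathscr O(O')). \]
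The interiors of finitely many such~$O$ cover~$M$, and we take the same~$\theta$ for all of them.

Let $u$ be bounded on~$\tilde M$, and let $\varepsilon$ be the supremum of $\abs{u(z)-u(w)}$ for $z,w\in\tilde M(K)$. If $z$ and~$w$ lie in one sheet over one of the sets~$O$, then $\abs{u(z)-u(w)}\leq\theta\varepsilon$. Any two $K$-points are joined by a finite chain of such sheets with overlapping interiors. The ultrametric inequality gives $\varepsilon\leq\theta\varepsilon$, so that $\varepsilon=0$.
\end{proof}

\section{Local subgroups of algebraic groups}

\subsection{}
A \emph{local subgroup} of~$G$ is a germ~$S$ of analytic subset at~$e$ which is stable under $(g,h)\mapsto g^{-1}h$. In any coordinates centered at~$e$, the polydiscs with small equal radii are subgroups. The trace of~$S$ on such a polydisc is a group, hence is smooth. We can therefore represent~$S$ by an analytic subgroup which is itself a polydisc. Its Zariski closure is a connected algebraic subgroup, independent of this choice.

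An analytic map $\theta\colon D\to G$ is \emph{directed by~$S$ at $x\in D(K)$} if $\theta(x)^{-1}\theta$ sends a neighborhood of~$x$ into~$S$. It is \emph{directed by~$S$} if this holds at every $K$-point. This property is preserved by composition on the right with any analytic map and, when $G$ is commutative, by sums.

\begin{lemm}\label{lemm.core}
There is a connected algebraic subgroup $N(S)$ of~$G$, whose germ at~$e$ is contained in~$S$, with the following property. If $D$ is an irreducible variety and $\theta\colon D\to G$ is an algebraic morphism directed by~$S$ at some $K$-point~$x$, then $\theta(D)\subset\theta(x)N(S)$.
\end{lemm}
\begin{proof}
Let $N$ be the group generated by all the sets $\theta(x)^{-1}\theta(D)$. By \cite[I.2.2]{borel}, it is closed and connected, and it is a finite product of such sets and of their inverses. We thus have a surjective morphism $\Theta\colon D\to N$ from an irreducible variety, and a point $x\in D(K)$, such that $\Theta(x)=e$ and $\Theta$ sends a neighborhood of~$x$ into~$S$.

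The morphism~$\Theta$ is flat on a dense Zariski open subset, hence at $K$-points~$x'$ arbitrarily close to~$x$. At such a point it induces an injection of analytic local rings, so that $S$ contains a neighborhood of $\Theta(x')$ in~$N$. The identity principle, applied on a small polydisc of~$N$ centered at~$e$, shows that $S$ contains this polydisc.
\end{proof}

In particular, $N(S)$ is the largest connected algebraic subgroup whose germ lies in~$S$.

\begin{lemm}\label{lemm.commutator}
Let $H$ be the Zariski closure of~$S$. Then $N(S)$ contains the commutator subgroup of~$H$. The image~$S'$ of~$S$ in the commutative group $H/N(S)$ is a local subgroup, and $N(S')$ is trivial.
\end{lemm}
\begin{proof}
For $h\in H(K)$, set $c_h(x)=hxh^{-1}x^{-1}$. Let $T$ be an analytic germ at~$e$ in~$H$. The set of~$h$ such that $c_h$ maps the germ~$T$ into the germ~$S$ is Zariski closed. Indeed, this condition can be tested on the jets of~$c_h$ at~$e$, and these are regular functions of~$h$.

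For $T=S$, this set contains $S(K)$, hence is all of $H(K)$. Let $D$ be a small polydisc subgroup of~$H$ in which $S$ is a closed subpolydisc. By the identity principle on~$S$, we get $c_h(x)\in S$ for all $h\in D(K)$ and $x\in S(K)$. Since $c_x(h)=c_h(x)^{-1}$, the map~$c_x$ sends the germ of~$H$ into~$S$ for every $x\in S(K)$. Taking for~$T$ the germ of~$H$, we see that the same holds for every $x\in H(K)$. Lemma~\ref{lemm.core} now gives $c_x(H)\subset N(S)$.

The quotient map $q\colon H\to H/N(S)$ is smooth, so it has a local analytic section~$\sigma$ through~$e$. As $S$ contains the germ of $N(S)$, one has $S=q^{-1}(S')$ near~$e$, where $S'=\sigma^{-1}(S)$. Thus $S'$ is a local subgroup. The connected group $q^{-1}(N(S'))$ has its germ in~$S$, and therefore equals $N(S)$.
\end{proof}

\section{The local subgroup attached to a piece of a leaf}\label{sec.leaf}

\subsection{}
We keep the notation of \S\ref{ss.bundles}. In this section $G$ is any connected algebraic group, and $X$ need not be proper. Let $Z$ be an analytic subset of~$\bar E$ and let $z$ be a $K$-point of $Z\cap E$. A lift~$\tilde z$ of~$z$ to $\tilde X\times G$ defines a germ of map
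\[ \psi_z=\phi(\tilde z)^{-1}\phi\colon(Z,z)\to(G,e), \]
which does not depend on the lift. For an ideal~$I$ of the analytic local ring $\mathscr O_{G,e}$ and $k\geq0$, set
\[ \ell_{I,k}(z)=\dim_K\mathscr O_{Z,z}\big/\big(\psi_z^*(I)\mathscr O_{Z,z}+\mathfrak m_z^{k+1}\big). \]

\begin{lemm}\label{lemm.semicont}
For every integer~$c$, the $K$-points $z$ of $Z\cap E$ such that $\ell_{I,k}(z)\geq c$ are exactly the $K$-points of~$E$ which belong to a certain analytic subset of~$Z$.
\end{lemm}
\begin{proof}
Let $\mathscr P^k$ denote sheaves of principal parts of order~$k$. They are coherent sheaves of algebras, with fiber $\mathscr O_z/\mathfrak m_z^{k+1}$ at a $K$-point~$z$. The left translates of~$I$ define a subbundle~$\mathscr J$ of~$\mathscr P^k_G$. Let $\bar{\mathscr J}\subset\mathscr P^k_{\bar G}$ be the algebraic sheaf of sections whose restriction to~$G$ lies in~$\mathscr J$. It is coherent and invariant under left translations.

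On the inverse image of~$Z$ in $\tilde X\times\bar G$, form the quotient of~$\mathscr P^k$ by the ideal generated by the image of $\phi^*\bar{\mathscr J}$. This sheaf is $\Gamma$-equivariant, so it descends to a coherent sheaf on the whole of~$Z$. Its fiber at a $K$-point~$z$ of $Z\cap E$ has dimension $\ell_{I,k}(z)$. The lemma follows from the semicontinuity of the fiber dimension of a coherent sheaf.
\end{proof}

\begin{prop}\label{prop.local}
Let $A$ be an irreducible analytic subset of an open subset of~$\tilde X$, and let $Z$ be the Zariski closure in~$\bar E$ of the image of $A\times\{e\}$. Let $Z^\circ$ be the smooth locus of $Z\cap E$. There is a local subgroup~$S$ of~$G$ such that
\[ \dim S\leq\dim Z-\dim A \]
and such that the restriction of~$\phi$ to the inverse image of~$Z^\circ$ is directed by~$S$.
\end{prop}
\begin{proof}
The space~$Z$ is irreducible; let $m$ be its dimension. We identify $A$ with $A\times\{e\}$. The $K$-points of any non-empty open subset of~$A$ have Zariski dense image in~$Z$, so we may assume that $A$ lies over~$Z^\circ$. Let $d$ be the least value of $\dim\psi_z^{-1}(e)$ for~$z$ in the image of $A(K)$, attained at the image of $z_0\in A(K)$. Since $\phi$ is constant on~$A$, we have $d\geq\dim A$.

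A noetherian local $K$-algebra with residue field~$K$ has dimension~$\geq d$ if and only if its quotient by $\mathfrak m^{k+1}$ has length $\geq\binom{k+d}d$ for all~$k$. Lemma~\ref{lemm.semicont}, for $I=\mathfrak m_e$, thus shows that $\dim\psi_z^{-1}(e)\geq d$ at every $K$-point of $Z\cap E$.

We now identify~$Z$ locally with its inverse image near~$z_0$. Choose functions $t=(t_1,\dots,t_d)$ which form a system of parameters of the fiber $\phi^{-1}(e)$ at~$z_0$. By \cite[\S3.1]{ber93}, $(\phi,t)$ induces a finite morphism $O\to D\times D'$, where $O$ is a neighborhood of~$z_0$ in~$Z^\circ$, $D$ is a polydisc subgroup of~$G$, and $D'$ is a polydisc of dimension~$d$. We may assume that $z_0$ is the only point above $(e,0)$. Every non-empty fiber of $\phi|_O$ over a $K$-point has dimension~$\geq d$ and is finite over~$D'$, hence maps onto~$D'$. The image of~$O$ is therefore $S\times D'$, where $S$ is an analytic subset of~$D$ of dimension $m-d\leq m-\dim A$. Moreover, the image under~$\phi$ of every neighborhood of~$z_0$ contains a neighborhood of~$e$ in~$S$.

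Let $I$ be the ideal of the germ of~$S$ at~$e$. At a $K$-point~$z$ of $A\cap O$, one has $\psi_z=\phi$, so that $\psi_z^*(I)=0$ and $\ell_{I,k}(z)=\binom{k+m}m$. By lemma~\ref{lemm.semicont}, $\ell_{I,k}\geq\binom{k+m}m$ at all $K$-points of $Z\cap E$. At a smooth point~$z$, this says that $\psi_z^*(I)\subset\mathfrak m_z^{k+1}$. As $k$ is arbitrary, $\psi_z$ maps into~$S$ for every $z\in Z^\circ(K)$.

It remains to see that $S$ is a local subgroup. Let $O'\subset O$ be a polydisc containing~$z_0$, and let $z\in O'(K)$. The points $w\in O'$ such that $\phi(z)^{-1}\phi(w)\in S$ form an analytic subset of~$O'$ which contains a neighborhood of~$z$, hence equals~$O'$. Thus $\phi(O'(K))^{-1}\phi(O'(K))\subset S$, and $\phi(O'(K))$ contains a neighborhood of~$e$ in $S(K)$.
\end{proof}

\section{From local subgroups to algebraic subgroups}

\subsection{}
Assume now that $X$ is proper. Let $M$ be an irreducible analytic subset of~$\bar E$, let $\tilde M$ be an irreducible component of its inverse image in $\tilde X\times\bar G$, and let $\Delta\subset\Gamma$ be the stabilizer of~$\tilde M$. Let $M^\circ$ be a non-empty smooth Zariski open subset of~$M$ contained in~$E$. Its inverse image~$\tilde M^\circ$ in~$\tilde M$ is a connected $\Delta$-covering of~$M^\circ$.

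\begin{prop}\label{prop.global}
Assume that $\phi|_{\tilde M^\circ}$ is directed by a local subgroup~$S$, and that $\phi(z_0)=e$ for some $z_0\in\tilde M^\circ(K)$.
\begin{enumerate}
\item If $E_B$ is projective and $B$ has good reduction, then $\phi(\tilde M^\circ)$ and $\rho(\Delta)$ are contained in $N(S)$.
\item If $G$ is linear, then $\rho$ maps a subgroup of finite index of~$\Delta$ into $N(S)$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{Reduction to a commutative group}\label{ss.reduction}
Let $H$ be the Zariski closure of~$S$. By the identity principle, $\phi(\tilde M^\circ)\subset H$. In particular, $\rho(\delta)=\phi(\delta z_0)$ belongs to~$H$ for every $\delta\in\Delta$. Let $G'=H/N(S)$ and~$S'$ be as in lemma~\ref{lemm.commutator}; we write~$G'$ additively. We obtain a map $\phi'\colon\tilde M^\circ\to G'$ directed by~$S'$, and a homomorphism $\rho'\colon\Delta\to G'(K)$, such that
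\[ \phi'(z_0)=0,\qquad\phi'(\delta z)=\phi'(z)+\rho'(\delta). \]
We must show that $\phi'=0$ in case~(1), and that $\rho'(\Delta)$ is finite in case~(2). Since $N(S')$ is trivial, lemma~\ref{lemm.core} gives:
\begin{itemize}
\item[$(*)$] \emph{An algebraic morphism from an irreducible variety to~$G'$ which is directed by~$S'$ at one $K$-point is constant.}
\end{itemize}

\subsection{The projective case: restriction to curves}\label{ss.curves}
In case~(1), $M$ is a projective variety. Choose algebraic \'etale coordinates at the image of~$z_0$. In a small polydisc centered there, the lines through the origin are open subsets of algebraic curves. By the identity principle, it suffices to show that $\phi'$ vanishes on each of these lines.

Let thus $C$ be a smooth connected projective curve of genus~$g$ with a morphism to~$M$, sending a point~$x_0$ to the image of~$z_0$. Let $\tilde C$ be the universal topological covering of~$C^\an$. The morphism lifts to $\tilde C\to\tilde M$, with a lift~$\tilde x_0$ of~$x_0$ going to~$z_0$. Let $C^\circ$ and~$\tilde C^\circ$ be the inverse images of~$M^\circ$. We still write~$\phi'$ for the induced map $\tilde C^\circ\to G'$, and we shall prove that it is zero.

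Say that a map to~$G'$, defined on a smooth analytic curve outside a discrete set of $K$-points, is \emph{meromorphic} if near each missing point~$c$ it comes from a point of~$G'$ with values in the fraction field of~$\mathscr O_c$. The map~$\phi'$ is meromorphic on~$\tilde C$, because $\phi$ extends to a map $\tilde C\to\bar G$. Sums of meromorphic maps are meromorphic. On a projective curve, a meromorphic map extends to a map into a projective completion of~$G'$, and so is algebraic by \textsc{gaga}.

Let $J$ be the Jacobian of~$C$ and let $\tilde J\to J^\an$ be its Raynaud uniformization, with kernel~$\Lambda$. The group~$\tilde J$ is an extension of an abelian variety~$B_J$ by a torus~$T_J$. The Abel-Jacobi map based at~$x_0$ lifts to $\iota\colon\tilde C\to\tilde J$ with $\iota(\tilde x_0)=0$, and it identifies~$\Lambda$ with the abelianization of $\pi_1(C^\an)$; see \cite[theorem~1.3, \S\S3--4]{br}.

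For $r\geq1$, use the sum map $C^r\to J$ to form $F_r=(C^\circ)^r\times_J\tilde J$. For $(x_1,\dots,x_r;a)\in F_r$, choose lifts~$\tilde x_i$ such that $\sum\iota(\tilde x_i)=a$, and set
\[ \Phi_r(x_1,\dots,x_r;a)=\sum\phi'(\tilde x_i). \]
Two choices of lifts differ by elements of $\pi_1(C^\an)$ whose product lies in the commutator subgroup. As $G'$ is commutative, $\Phi_r$ is a well defined analytic map $F_r\to G'$. It is symmetric in the~$x_i$ and directed by~$S'$.

\begin{lemm}\label{lemm.jacobian}
There is an analytic homomorphism $u\colon\tilde J\to G'$, directed by~$S'$, such that $\phi'=u\circ\iota$ on~$\tilde C^\circ$.
\end{lemm}
\begin{proof}
We first show that, on $K$-points, $\Phi_r(x;a)$ depends only on~$a$. Let $(x;a)$ and $(y;a)$ be two $K$-points of~$F_r$. The divisors $\sum x_i$ and $\sum y_i$ are linearly equivalent, and we may assume that they are distinct. Lift the pencil which joins them along the finite map $C^r\to\operatorname{Sym}^rC$. We get a smooth connected projective curve~$C'$ and a morphism $\xi\colon C'\to C^r$, with constant sum in~$J$, whose image contains a permutation of~$x$ and a permutation of~$y$.

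The map $c\mapsto\Phi_r(\xi(c);a)$ is defined on $\xi^{-1}((C^\circ)^r)$ and is directed by~$S'$. Near any point of~$C'$ it is a sum $\sum\phi'\circ\tilde\xi_i$, where the $\tilde\xi_i$ are local lifts of the components of~$\xi$. Each~$\xi_i$ is either nonconstant or constant with value in~$C^\circ$, so this sum is meromorphic. It is therefore algebraic, and constant by~$(*)$. This proves our assertion.

Write $u(a)=\Phi_r(x;a)$. Appending copies of~$x_0$ shows that this value does not depend on~$r$. The sum map $(C^\circ)^r\to J$ is surjective for $r\geq2g$, so $u$ is defined on all of $\tilde J(K)$. Concatenating tuples shows that $u$ is additive, and $\phi'=u\circ\iota$ on $K$-points. This ends the proof if $g=0$.

If $g\geq1$, the sum map $(C^\circ)^g\to J$ is a finite \'etale Galois covering with group~$\mathfrak S_g$ over a non-empty Zariski open subset~$U$ of~$J$. Hence $\Phi_g$ descends to an analytic map on the inverse image~$\tilde U$ of~$U$ in~$\tilde J$. This map agrees with~$u$ on $K$-points, and it is directed by~$S'$ since \'etale maps are local isomorphisms at $K$-points. The translates of~$\tilde U$ by $\tilde J(K)$ cover~$\tilde J$, so additivity shows that $u$ is analytic and directed by~$S'$ everywhere.
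\end{proof}

\subsection{End of the projective case}
By Poincar\'e's reducibility theorem, the abelian part of~$G'$ has a homomorphism with finite kernel to~$B$. Every analytic map from~$\Gm$ to an abelian variety with good reduction is constant~\cite{cherry}. Thus $u$ maps~$T_J$ into the linear part of~$G'$.

An analytic homomorphism $t\mapsto\sum a_kt^k$ from~$\Gm$ to $\GL(r)$ is algebraic, because the~$a_k$ are pairwise orthogonal idempotents, and so almost all vanish. Hence $u|_{T_J}$ is algebraic, and it is trivial by~$(*)$. Then $u$ factors through an analytic homomorphism $B_J\to G'$ directed by~$S'$. This one is algebraic by \textsc{gaga}, and trivial by~$(*)$ again. So $\phi'=0$, and assertion~(1) is proved.

\medskip
We turn to case~(2). Now $G'=\Gm^s\times U$, where $U$ is a commutative unipotent group.

\begin{lemm}\label{lemm.slopes}
Let $D$ be a smooth connected analytic space and let $\theta\colon D\to G'$ be directed by~$S'$. For every character~$\chi$ of~$G'$, the function $\abs{\chi\circ\theta}$ is constant.
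\end{lemm}
\begin{proof}
In positive characteristic, we multiply~$\theta$ by a power of the characteristic, so that its component in~$U$ is zero. In characteristic zero, $U$ is a vector space.

Suppose first that $D$ is an open annulus. After rescaling, it contains the closed annulus $\varrho\leq\abs t\leq\varrho^{-1}$ for some $\varrho<1$. With products taken coordinatewise, we can write
\[ \theta(t)=\big(c\,t^m\,v(t),\ w(t)\big), \]
where $c\in(K^\times)^s$, $m\in\Z^s$, and each coordinate of~$v$ satisfies $\abs{v_i-1}<1$. We must show that $m=0$. For a positive integer~$k$ such that $\abs k=1$ in~$K$, set
\[ v^{(k)}(t)=\prod_{\zeta^k=1}\frac{v(\zeta t)}{v(\zeta)},\qquad w^{(k)}(t)=\sum_{\zeta^k=1}\big(w(\zeta t)-w(\zeta)\big). \]
These are Laurent series in~$t^k$, bounded on the closed annulus independently of~$k$, with values $1$ and~$0$ at $t=1$. By Cauchy's inequalities, $v^{(k)}-1$ and~$w^{(k)}$ are $O(\varrho^k)$ uniformly on $\abs t=1$.

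The germ at $t=1$ of $\sum_\zeta(\theta(\zeta t)-\theta(\zeta))=(t^{km}v^{(k)},w^{(k)})$ takes its values in~$S'$. Multiplication by~$k$ is an automorphism of the germ of~$G'$ at~$0$, and of the germ~$S'$. Hence the germ
\[ \theta_k(t)=\big(t^m\,v^{(k)}(t)^{1/k},\ w^{(k)}(t)/k\big) \]
takes its values in~$S'$ too. Since $\abs k=1$, the Taylor coefficients of~$\theta_k$ at~$1$ converge to those of $(t^m,0)$ as $k\to\infty$. If $h$ belongs to the ideal of~$S'$, each Taylor coefficient of $h\circ\theta_k$ is a fixed polynomial in finitely many of these coefficients; hence $h(t^m,0)=0$. Thus $t\mapsto(t^m,0)$ is directed by~$S'$ at~$1$, and $(*)$ gives $m=0$.

The conclusion then holds on a connected regular affinoid curve. Indeed, by the semistable reduction theorem~\cite{bl}, the complement of a suitable non-empty finite set is a disjoint union of open discs and open annuli. On each of them $\abs{\chi\circ\theta}$ is constant. By continuity, this function takes finitely many values, hence only one.

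In general, it suffices to treat a connected affinoid domain~$D_0$ of~$D$. It is irreducible, and Noether normalization gives a finite surjective map~$\pi$ from~$D_0$ to a closed polydisc. Consider the disc cut out by the line through two $K$-points of this polydisc. Each irreducible component of its inverse image is a curve, and maps onto that disc. On such a component $\abs{\chi\circ\theta}$ is constant, as one sees on the normalization. Therefore the finite set of values of $\abs{\chi\circ\theta}$ on a fiber of~$\pi$ over a $K$-point does not depend on that point. Since $K$-points are dense and $D_0$ is connected, the function is constant.
\end{proof}

\subsection{End of the linear case}
For every character~$\chi$, the function $\chi\circ\phi'$ is bounded on~$\tilde M^\circ$, by lemma~\ref{lemm.slopes}. By Riemann's extension theorem \cite[\S3.3]{ber90}, it extends to a bounded function on the normalization of~$\tilde M$, which is a connected $\Delta$-covering of the normalization of~$M$. By lemma~\ref{lemm.liouville}, it is constant. Thus $\phi'$ and~$\rho'$ take their values in~$U$.

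In characteristic zero, the local subgroup $S'\cap U$ is determined by its Lie algebra, so it is the germ of a linear subspace. It is trivial by~$(*)$, whence $\phi'=0$ and $\rho'=0$. In positive characteristic, $U(K)$ is a commutative torsion group. The group~$\Delta$ is finitely generated, since it acts properly and cocompactly on a connected locally compact space. Hence $\rho'(\Delta)$ is finite. Proposition~\ref{prop.global} is proved.\qed

\section{Proof of theorems~\ref{mt}, \ref{theo.as} and~\ref{theo.bundle}}

\subsection{Proof of theorem~\ref{theo.bundle}}\label{ss.proof-bundle}
Let $\tilde Z$ be the irreducible component of the inverse image of~$Z$ which contains $A\times\{e\}$, and let $\Delta$ be its stabilizer. Let $S$ be given by proposition~\ref{prop.local}. We apply proposition~\ref{prop.global} to $M=Z$, $M^\circ=Z^\circ$ and a $K$-point of $A\times\{e\}$ lying over~$Z^\circ$. It shows that $\rho$ maps a subgroup of finite index of~$\Delta$ into $N(S)$.

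By the proper mapping theorem, the image of~$Z$ in~$X$ is~$V$. By lemma~\ref{lemm.index}, $\Delta$ has finite index in~$\Gamma_V$. Hence $H_V\subset N(S)$, and
\[ \dim H_V\leq\dim N(S)\leq\dim S\leq\dim Z-\dim A. \qquad\qed \]

\subsection{Proof of theorem~\ref{theo.as}}\label{ss.proof-as}
Let us check that theorem~\ref{theo.bundle} applies under condition~(b). Let $\alpha\colon P\to\operatorname{Alb}(P)$ be the Albanese morphism. By the theorem of Nishi and Matsumura (see the introduction of~\cite{brion}), $G$ acts on $\operatorname{Alb}(P)$ by translations, through a homomorphism $\beta\colon B\to\operatorname{Alb}(P)$ with finite kernel. The map $(z,b)\mapsto(p(z),\alpha(z)-\beta(b))$ then induces a finite morphism $E_B\to X\times\operatorname{Alb}(P)$. So $E_B$ is projective, by \textsc{gaga}.

Write $H=H_V$, and let $\tilde Z$ be as in \S\ref{ss.proof-bundle}. At each of its points, $\tilde Z$ has dimension at least $\dim A+\dim H$. We shall bound this dimension from above, using two constraints.

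Let $H^+$ be the Zariski closure of~$\Gamma_V$ in~$G$. The translates of $\tilde V\times\bar{H^+}$, indexed by $\Gamma/\Gamma_V$, form a locally finite family. Their union is a $\Gamma$-stable analytic subset containing $A\times\{e\}$, hence containing~$\tilde Z$. As $\tilde V$ is the only component of $p^{-1}(V)$ which contains~$A$, we get $\tilde Z\subset\tilde V\times\bar{H^+}$.

Next, let $\mathscr N$ be the Zariski closure in $P\times\bar G\times\bar P$ of the graph of the map $P\times G\to P$, $(z,g)\mapsto g^{-1}z$. Consider the points $(z,g,y)$ of~$\mathscr N$ such that $z\in\Omega$ and $(y,p(z))\in\mathscr G$. By the proper mapping theorem, their image in $\Omega\times\bar G$ is an analytic subset. It is $\Gamma$-stable and contains $A\times\{e\}$, hence~$\tilde Z$.

Consequently, near $(a,e)$, where $a\in A(K)$, the points $(z,g)$ of~$\tilde Z$ satisfy
\begin{equation}\label{eq.constraints}
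z\in\tilde V,\qquad g\in H,\qquad(g^{-1}z,p(z))\in\mathscr G,\qquad g^{-1}z\in Y,
\end{equation}
the last condition being a consequence of the third. The fiber through $(a,e)$ of the map $(z,g)\mapsto(g^{-1}z,p(z))$ is locally contained in $\{a\}\times\operatorname{Stab}_H(a)$. Hence $\dim\tilde Z\leq\dim\mathscr G+\dim H-\dim(H\cdot a)$, which proves~(2).

The variety~$Q$ is irreducible, stable under~$H^+$, and contains~$Y$. We claim that the action map $\mu\colon H\times Y\to Q$ is dominant. Let $Q'$ be the Zariski closure of $H^+\cdot Y$. The analytic subset $Q'\cap\tilde V$ is stable under~$\Gamma_V$, so its translates under~$\Gamma$ form a locally finite family. Their union is the inverse image of an analytic subset of~$V$ containing $p(A)$, hence is $p^{-1}(V)$. It follows that $\tilde V\subset Q'$ and $Q'=Q$. Since $H$ has finite index in~$H^+$, the claim follows.

The fibers of~$\mu$ have dimension $\dim H+\dim Y-\dim Q$ on a dense open subset. This subset is $H$-stable, hence of the form $H\times Y^\circ$. Choose $a\in A(K)\cap Y^\circ$. By~\eqref{eq.constraints}, the map $(z,g)\mapsto(g,g^{-1}z)$ embeds the germ of~$\tilde Z$ at $(a,e)$ into $\mu^{-1}(\tilde V)$. Therefore
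\[ \dim A+\dim H\leq\dim\tilde Z\leq\dim V+\dim H+\dim Y-\dim Q, \]
which proves~(1).\qed

\subsection{Proof of theorem~\ref{mt}}\label{ss.proof-mt}
Let $W$ be an irreducible algebraic subset of~$\Omega$. Let $V'$ be the Zariski closure of $p(W)$, and let $\tilde V'$ be the component of $p^{-1}(V')$ containing~$W$. Apply theorem~\ref{theo.as}\,(1) to $A=W$. Since $\dim Y=\dim A$, the Zariski closure of~$\tilde V'$ in~$P$ has dimension at most $\dim V'$. Thus $\tilde V'$ is bi-algebraic. If $W\subset p^{-1}(V)$, then $W\subset\tilde V'\subset p^{-1}(V)$, and maximality gives $W=\tilde V'$.\qed

\section{Geodesic subvarieties of products of Mumford curves}

We work in the situation of \S\ref{ss.mumford}.

\subsection{}\label{ss.orbit}
Let $H$ be a connected algebraic subgroup of $\PGL(2)^n$ which projects onto each factor. A Borel subgroup of~$H$ projects onto a Borel subgroup of each factor, so it has exactly one fixed point in~$\P_1^n$. Hence $H$ has a unique closed orbit~$Q_H$ in~$\P_1^n$. Let us describe it.

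The radical of~$H$ projects trivially to each factor, so $H$ is semisimple. The $i$th projection is nontrivial on exactly one almost simple factor $H_{\alpha(i)}$ of~$H$, on which it is an isogeny. The flag variety of each~$H_\alpha$ is thus a projective line, with coordinate~$t_\alpha$, and $Q_H$ is parameterized by $z_i=\tau_i(t_{\alpha(i)})$, where the~$\tau_i$ are bijective equivariant morphisms. In each fiber of the map~$\alpha$, choose an index~$i$ for which $\deg\tau_i$ is least. The chosen coordinates are free on~$Q_H$, and $Q_H$ is defined by one equation $z_j=\tau(z_i)$ for each other index~$j$. Here $i$ is the chosen index such that $\alpha(i)=\alpha(j)$, and $\tau=\tau_j\tau_i^{-1}$ is a bijective morphism such that $\tau h_i=h_j\tau$ for all $h\in H(K)$.

\begin{prop}\label{prop.geodesic}
Let $V$ be an irreducible subvariety of~$X$, let $\tilde V$ be an irreducible component of $p^{-1}(V)$, and let $Q$ be its Zariski closure in~$\P_1^n$. Then $Q$ is an orbit of~$H_V$, and $Q\cap\Omega$ is irreducible and geodesic. If $z_i$ is not constant on~$\tilde V$, then $H_V$ projects onto the $i$th factor.
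\end{prop}
\begin{proof}
If $z_i$ is constant on~$\tilde V$, the $i$th projection of~$\Gamma_V$ is trivial, and we discard this coordinate. Then $V$ maps onto each~$X_i$. By lemma~\ref{lemm.index}, applied to the covering $\Omega_i\to X_i$, the projection of~$\Gamma_V$ has finite index in~$\Gamma_i$. So has the projection~$\Delta_i$ of $\Delta=\Gamma_V\cap H_V$. Being free of rank~$\geq2$, the group~$\Delta_i$ is Zariski dense in $\PGL(2)$. Thus \S\ref{ss.orbit} applies to $H=H_V$.

Let $z_j=\tau(z_i)$ be one of the equations of~$Q_H$. Then $\tau\Delta_i\tau^{-1}=\Delta_j$, and hence $\tau(\mathscr L_i)=\mathscr L_j$. It follows that $Q_H\cap\Omega$ is isomorphic to a product of some of the~$\Omega_i$, and so is irreducible and geodesic. It remains to prove that $\tilde V\subset Q_H$, for then $Q=Q_H$, since $Q$ is stable under~$H$.

The maps $a=\tau(z_i)$ and $b=z_j$ from~$\tilde V$ to~$\Omega_j$ are both equivariant for the projection $\Delta\to\Delta_j$. For distinct points $\xi,\eta\in\mathscr L_j$, the cross-ratio
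\[ u_{\xi,\eta}=\frac{(a-\xi)(b-\eta)}{(a-\eta)(b-\xi)} \]
is an analytic function on~$\tilde V$, and $u_{\xi,\eta}(\delta z)=u_{\delta_j^{-1}\xi,\delta_j^{-1}\eta}(z)$ for $\delta\in\Delta$. Let $\mathfrak F$ be a compact subset of~$\tilde V$ whose translates under~$\Delta$ cover~$\tilde V$. The compact sets $a(\mathfrak F)$ and $b(\mathfrak F)$ lie at some chordal distance $c>0$ from~$\mathscr L_j$, so $\abs{u_{\xi,\eta}}\leq c^{-2}$ on~$\mathfrak F$ for all $\xi,\eta$. The same bound then holds on~$\tilde V$, and every~$u_{\xi,\eta}$ is constant by lemma~\ref{lemm.liouville}, applied to the normalizations.

Choose the coordinate so that $0,1,\infty\in\mathscr L_j$. Then $a/b$ and $(a-1)/(b-1)$ are constant, whereas $b$ is not. This forces $a=b$.
\end{proof}

\subsection{}\label{ss.recover}
If $\tilde V$ is algebraic, it equals $Q\cap\Omega$. Thus \emph{bi-algebraic subsets of~$\Omega$ are geodesic}. In general, the stabilizer of $Q\cap\Omega$ in~$\Gamma$ acts cocompactly on it, by the commensurability conditions, so $Q\cap\Omega$ is bi-algebraic by the proper mapping theorem. Both inequalities of theorem~\ref{theo.as} therefore take the form which is familiar for Shimura varieties.

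Let us deduce theorem~\ref{theo.cll}, for arbitrary Schottky subgroups of $\PGL(2,F)$ of ranks~$\geq2$. Take $K=\C_p$ and let $W_0$ be an irreducible component of~$W_K$. By \S\ref{ss.proof-mt}, it lies in a geodesic subset~$W_1$ of $p^{-1}(V_K)$. The homographies in the equations of~$W_1$ map an infinite subset of $\P_1(F)$ into $\P_1(F)$, so they belong to $\PGL(2,F)$. The constants in these equations are constant coordinates of~$W_0$, so they are algebraic over~$F$. Hence $W_1$ is defined over a finite extension of~$F$. Its image in the $F$-analytic space~$\Omega$ is an irreducible algebraic subset of $p^{-1}(V)$ containing~$W$. By maximality $\dim W_1=\dim W$, and $W_0=W_1$ is geodesic, in particular flat.

\subsection{Proof of theorem~\ref{theo.analytic}}
We discard the constant components of~$f$. Let $V$ be the Zariski closure of $p(f(W))$. We apply proposition~\ref{prop.local} to the covering $R\times\Omega\to R\times X$, taking for~$A$ the graph of~$f$ over a polydisc contained in~$W$. This gives an irreducible analytic subset~$Z$ of $R\times\bar E$, lying over $R\times V$, and a local subgroup~$S$ such that $\dim R+\dim S\leq\dim Z$. Put $N=N(S)$.

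Let $\tilde Z\subset R\times\Omega\times\bar G$ be the component of the inverse image of~$Z$ which contains $A\times\{e\}$. With $\mathscr N$ as in \S\ref{ss.proof-as}, the condition $(z,g,f(y))\in\mathscr N$ defines a $\Gamma$-stable analytic subset containing $A\times\{e\}$. So $z=g\cdot f(y)$ at every point $(y,z,g)$ of~$\tilde Z$ with $g\in G$. Near a $K$-point of $A\times\{e\}$ lying over~$Z^\circ$, one also has $g\in S$. Comparing dimensions, we find a polydisc $D\subset W$ and a representative of~$S$ such that
\begin{equation}\label{eq.open}
\{(y,\ g\cdot f(y),\ g)\;;\;y\in D,\ g\in S\}
\end{equation}
is an open subset of~$\tilde Z$ lying over~$Z^\circ$.

Let $y\in D(K)$. The fiber of~$Z$ over~$y$ is an analytic subset of~$\bar E$, smooth at the image of $(f(y),e)$. Let $M$ be its irreducible component through this point, let $\tilde M$ be the component above~$M$ through $(f(y),e)$, and let $V_y$ be the image of~$M$ in~$X$. We apply proposition~\ref{prop.global}\,(1), taking for~$M^\circ$ the set of smooth points of~$M$ which lie in~$Z^\circ$. It shows that $\phi(\tilde M^\circ)\subset N$; in particular $S$ is open in~$N$. Together with lemma~\ref{lemm.index}, it also shows that the image~$\tilde V_y$ of~$\tilde M$ in~$\Omega$ is a component of $p^{-1}(V_y)$, and that $H_{V_y}\subset N$. We have
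\[ S\cdot f(y)\subset\tilde V_y\subset\bar{N\cdot f(y)}, \]
so the Zariski closure~$Q_y$ of~$\tilde V_y$ equals $\bar{N\cdot f(y)}$. By proposition~\ref{prop.geodesic}, $Q_y$ is an orbit of~$H_{V_y}$. It is therefore a closed orbit of~$N$, and $Q_y\cap\Omega$ is irreducible and geodesic.

We claim that $N$ projects onto each factor. Suppose that its $i$th projection is trivial. Then $z_i=f_i(y)$ on the open set~\eqref{eq.open}, hence on all of~$\tilde Z$. But $Z\to R$ is proper and its image contains~$D$, so $\tilde Z\to R$ is surjective. This gives $f_i(R)\subset\Omega_i$, contrary to the hypothesis. The $i$th projection of~$N$ thus has at most two fixed points in~$\P_1$. As $f_i$ is not constant, there is $y\in D(K)$ such that $z_i$ is not constant on~$Q_y$. By proposition~\ref{prop.geodesic}, the subgroup~$H_{V_y}$ of~$N$ projects onto the $i$th factor, which proves the claim.

By \S\ref{ss.orbit}, all the~$Q_y$ are equal to the unique closed orbit~$Q$ of~$N$. So $f(D)\subset Q$, and $f(R)\subset Q$ by the identity principle. Fix $y\in D(K)$. The orbit map $N\to Q$ is flat and $S$ is open in~$N$, so the analytic subset~$\tilde V_y$ contains a neighborhood of $f(y)$ in~$Q$. Hence $\tilde V_y=Q\cap\Omega$. The subvariety $V_y=p(Q\cap\Omega)$ then contains $p(f(W))$, and it is contained in~$V$. Thus $V=p(Q\cap\Omega)$.\qed

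\end{document}
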